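\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[shortlabels]{enumitem}

\newtheorem{DEF}{Definition}[section]
\newtheorem{REM}[DEF]{Remark}
\newtheorem{TM}[DEF]{Theorem}
\newtheorem{PROP}[DEF]{Proposition}
\newtheorem{LM}[DEF]{Lemma}
\newtheorem{COR}[DEF]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}

\title{Harnack inequality and volume growth for random walks on groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine which finitely generated groups carry a random walk, of arbitrary range, that satisfies a Harnack inequality. A scale invariant inequality is possible exactly on virtually nilpotent groups. An inequality between balls of polynomially related radii is possible exactly when the growth is at most $\exp(cr^\alpha)$ for some $\alpha<1$. An inequality with no restriction on the outer radius is possible exactly when the growth is subexponential. On every group of subexponential growth we construct a symmetric walk which satisfies a boundary Harnack inequality uniformly over all subsets and whose Martin boundary is a single point.
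\end{abstract}

\section{Introduction}
\noindent
Let $\Gamma$ be an infinite group with identity $e$, generated by a finite symmetric set $S$. Write $|x|$ for the word length and $d(x,y):=|x^{-1}y|$ for the word distance. Put $B(x,r):=\{y:d(x,y)\le r\}$, $B_r:=B(e,r)$ and $V(r):=\#B_r$. The group has polynomial growth if $V(r)\le cr^a$ for some $a,c$ and all $r\ge1$. It has subexponential growth if $r^{-1}\log V(r)\to0$.

A probability measure $\mu$ on $\Gamma$ defines the random walk $X_m=x\xi_1\cdots\xi_m$ started at $x$, where the steps $\xi_i$ are independent with law $\mu$. Its transition operator and Green function are
\[
Pf(x):=\sum_{y\in\Gamma}\mu(x^{-1}y)f(y),\qquad G(x,y):=\sum_{m\ge0}\bbP_x(X_m=y).
\]
For $D\subset\Gamma$ we let $G_D(x,y):=\sum_{m\ge 0}\bbP_x(X_m=y,\ X_0,\dots,X_m\in D)$. All walks in this paper are irreducible, that is, the support of $\mu$ generates $\Gamma$ as a semigroup. No moment condition is imposed. The walk is symmetric if $\mu(x)=\mu(x^{-1})$ for all $x$. A transient walk has a one-point Martin boundary if, for each $x$, the ratio $G(x,z)/G(e,z)$ converges as $|z|\to\infty$.

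\begin{DEF}
A function $f:\Gamma\to[0,\infty)$ is called harmonic in $A\subset\Gamma$ when $Pf=f$ on $A$. For $K>1$ and $r\ge1$, the outer radius $\Phi_K(r)$ is the smallest $R\ge r$ such that every such function which is harmonic in $B_R$ satisfies
\[
f(x)\le Kf(y),\qquad x,y\in B_r .
\]
If there is no such $R$, then $\Phi_K(r):=\infty$.
\end{DEF}

The function $\Phi_K$ is non-decreasing, and by translation invariance the centre of the balls plays no role. The scale invariant Harnack inequality is the statement that $\Phi_K(r)\le cr$ for some $K$ and $c$. Our main result says that the volume growth alone decides which kind of Harnack inequality a group admits.

\begin{TM}\label{tm:main}
Let $\Gamma$ be an infinite finitely generated group.
\begin{enumerate}[(a)]
\item Some random walk on $\Gamma$ satisfies $\Phi_K(r)\le cr$, $r\ge1$, for some $K,c$, if and only if $\Gamma$ is virtually nilpotent.
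\item Some random walk on $\Gamma$ satisfies $\Phi_K(r)\le cr^\theta$, $r\ge1$, for some $K,c,\theta$, if and only if $\log V(r)=O(r^\alpha)$ for some $\alpha\in(0,1)$.
\item Some random walk on $\Gamma$ satisfies $\Phi_K(r)<\infty$, $r\ge1$, for some $K$, if and only if $\Gamma$ has subexponential growth.
\item Some transient random walk on $\Gamma$ has a one-point Martin boundary if and only if $\Gamma$ has subexponential growth.
\end{enumerate}
In each case the walk can be chosen symmetric. In (b) it can in addition be given a finite moment of any prescribed order $\beta\in(0,1-\alpha)$.
\end{TM}

Behind this classification are a lower and an upper bound for the outer radius. Both are expressed through
\[
Z(r):=\sum_{x\in\Gamma}e^{-|x|/r},\qquad \Psi(r):=r\log Z(r),\qquad r>0 .
\]

\begin{TM}\label{tm:lower}
For every random walk on $\Gamma$ and every $K>1$ there is $c<\infty$ such that
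\[
\log Z\Big(\frac{2^n}{6\log K}\Big)\le c\sum_{j=0}^n\frac{\Phi_K(2^j)}{2^j},\qquad n\ge0 .
\]
\end{TM}

\begin{TM}[Harnack inequality]\label{tm:upper}
Let $\Gamma$ have subexponential growth, and let $4\le\rho_1<\rho_2<\cdots$ be powers of $4$ with $\rho_{k+1}\ge24k\Psi(2\rho_k)$. There is a symmetric transient random walk on $\Gamma$ with the following properties.
\begin{enumerate}[(i)]
\item Let $24\Psi(2\rho_k)\le r\le\rho_{k+1}$ for some $k$, let $R=3\Psi(8r)$, and let $D\subset\Gamma$ be arbitrary. If $f,h\ge0$ are harmonic in $D\cap B_R$ and vanish on $B_R\setminus D$, then
\begin{equation}\label{eq:BHI}
f(x)h(y)\le400\,f(y)h(x),\qquad x,y\in B_r .
\end{equation}
In particular, $\Phi_{400}(r)\le3\Psi(8r)$ for these $r$.
\item For every $r>\rho_1$ we have $\Phi_{400}(r)\le3\Psi\big(192\Psi(2r)\big)$.
\item For every infinite $D\subset\Gamma$ and all $x,y\in D$, the ratio $G_D(x,z)/G_D(y,z)$ converges as $|z|\to\infty$, $z\in D$.
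\end{enumerate}
\end{TM}

The ranges of $r$ in (i) can be made as long as we wish, and on long ranges the two bounds give the same exponent. Say that a walk \emph{attains the exponent $\theta$} if there is $K$ such that, for every $N$, there are arbitrarily large $r$ with $\Phi_K(s)\le s^\theta$ for all $s\in[r,r^N]$.

\begin{COR}\label{cor:exponent}
Assume that $\log\log V(r)/\log r\to\alpha\in(0,1)$. Then one symmetric walk attains every exponent larger than $1/(1-\alpha)$, and no walk attains an exponent smaller than $1/(1-\alpha)$.
\end{COR}

For the first Grigorchuk group \cite{Gri84} the limit exists and $\alpha\approx0.7674$ \cite{EZ20}, so the critical exponent is about $4.3$. If one asks for a bound at all scales at once, our results place the best exponent between $1/(1-\alpha)$ and $1/(1-\alpha)^2$. We do not determine it.

Much is known for walks with bounded steps. On groups of polynomial growth, symmetric walks of this kind satisfy the scale invariant Harnack inequality \cite{HS93,De97}. Barlow \cite{Ba05} showed that, for nearest neighbour walks on graphs, this inequality forces polynomial growth. Amir and Kozma \cite{AK17}, after earlier work of Bougerol and \'Elie \cite{BE95}, showed that finitely supported walks on groups of exponential growth have non-constant positive harmonic functions. Theorem \ref{tm:lower} gives the corresponding obstructions to a Harnack inequality with no assumption on the steps.

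For unbounded steps, Harnack inequalities were proved on $\mathbb Z^d$ and on other spaces of polynomial growth, see for instance \cite{BL02,CK03,MS19}. We know of no earlier example, on a group of intermediate growth, of a Harnack inequality with a constant independent of the scale, or of a one-point Martin boundary. Long steps may well work in the opposite direction: Erschler \cite{Er04} used them to produce non-constant bounded harmonic functions on such groups.

Several ideas in our proofs come from earlier papers. Chaining the Harnack inequality to bound the volume is in \cite{Ba05}. Mixtures of almost invariant measures on widely separated scales were used by Kaimanovich and Vershik \cite{KV83} and by Rosenblatt \cite{Ro81} to make all bounded harmonic functions constant. We compare a Poisson kernel with a product by means of an Ikeda--Watanabe formula and a mean exit time, as Kim and Mimica \cite{KM12} do for subordinate Brownian motions and Mimica and \v Sebek \cite{MS19} do for subordinate random walks. The use of Dynkin's formula to make such a comparison uniform in the domain is taken from \cite{BKK08,BKK15}.

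Section \ref{sec:prelim} relates $Z$ to the volume growth and lists the results that we quote. In Section \ref{sec:transition} we define our walks and bound an exponential moment of their short steps. Section \ref{sec:green} concerns the Green function of an arbitrary walk and contains the proof of Theorem \ref{tm:lower}. In Section \ref{sec:finite} we estimate the Green function of a finite set in terms of a mean exit time. Section \ref{sec:harnack} turns this into a bound for the Poisson kernel and completes the remaining proofs.

The letters $c,c_1,c_2,\dots$ stand for positive finite constants, numbered afresh in each proof. They may depend on the group, the walk and the fixed parameters, but never on the scale. Norms $\|\cdot\|_p$ and the scalar product refer to the counting measure.

\section{Preliminaries}\label{sec:prelim}
\noindent
We begin with elementary properties of $Z$ and then state three known theorems.

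\subsection{Properties of the functions $Z$ and $\Psi$}
\noindent
The function $Z$ is non-decreasing and larger than $1$. Therefore $\Psi(r)$ and $\Psi(r)/r$ are positive and non-decreasing.

\begin{LM}\label{lm:Z}
For all $r,R>0$,
\begin{equation}\label{eq:Z}
Z(r)\ge r,\qquad V(R)e^{-R/r}\le Z(r)\le(1+2r)\sup_{k\ge0}V(k)e^{-k/(2r)} .
\end{equation}
Consequently:
\begin{enumerate}[(a)]
\item $\Gamma$ has polynomial growth if and only if $\log Z(r)=O(\log r)$ as $r\to\infty$;
\item for $\alpha\in(0,1)$, $\log V(r)=O(r^\alpha)$ if and only if $\log Z(r)=O(r^{\alpha/(1-\alpha)})$;
\item $\Gamma$ has subexponential growth if and only if $Z(r)<\infty$ for all $r$.
\end{enumerate}
\end{LM}
\begin{proof}
An infinite group has elements of every length, so $Z(r)\ge\sum_{k\ge0}e^{-k/r}\ge r$. Restricting the sum to $B_R$ gives the second inequality. The third follows from $Z(r)\le\sum_kV(k)e^{-k/r}$ and $\sum_ke^{-k/(2r)}\le1+2r$.

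The upper bound in \eqref{eq:Z} gives the ``only if'' parts of (a)--(c). For (b) we use that $\sup_k(ck^\alpha-k/(2r))\le c_1r^{\alpha/(1-\alpha)}$. The ``if'' parts follow from $\log V(R)\le R/r+\log Z(r)$. Take $r=R$ in (a), $r=R^{1-\alpha}$ in (b), and $r$ fixed but arbitrarily large in (c).
\end{proof}

In particular $\Psi(r)\ge r$ for $r\ge3$.

\subsection{Known results}
\noindent
The first result is Gromov's theorem \cite{Gro81}, in the form due to van den Dries and Wilkie \cite{DW84}.

\begin{TM}\label{tm:gromov}
The group $\Gamma$ has polynomial growth if and only if it is virtually nilpotent. Otherwise $V(r)/r^a\to\infty$ for every $a$.
\end{TM}

The second is the Sobolev inequality of Varopoulos, see \cite{VSC92,CS93}.

\begin{TM}\label{tm:sobolev}
If $V(r)\ge c_1r^3$ for all $r\ge1$, then there is $c_2$ such that
\[
\|f\|_6^2\le c_2\sum_{s\in S}\|f(\cdot\,s)-f\|_2^2
\]
for all finitely supported $f$, and hence for all $f\in\ell^2(\Gamma)$.
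\end{TM}

The third, from \cite{HS93,De97}, is used only for the ``if'' part of Theorem \ref{tm:main}(a).

\begin{TM}\label{tm:HS}
If $\Gamma$ has polynomial growth and $\mu$ is uniform on $S\cup\{e\}$, then there are $K$ and $c$ with $\Phi_K(r)\le cr$ for all $r\ge1$.
\end{TM}

\section{Transition probability estimates}\label{sec:transition}
\noindent
In this section $\Gamma$ has subexponential growth. For $j\ge1$ put
\[
r_j:=4^j,\qquad q_j(x):=\frac{e^{-|x|/r_j}}{Z(r_j)},\qquad a_j:=\frac{8^{-j}}{Z(2r_j)} .
\]
Let $(b_j)_{j\ge1}$ be non-negative numbers with $\sum_jb_j\le1$, infinitely many of them positive. They will be chosen in Section \ref{sec:harnack}. Our step distribution is
\begin{equation}\label{eq:mu}
\mu:=\sum_{j\ge1}t_jq_j,\qquad t_j:=\frac{a_j+b_j}{\sum_i(a_i+b_i)} .
\end{equation}
It is symmetric and strictly positive, and $t_j\ge(a_j+b_j)/2$. A step is made by drawing a label $j$ with probability $t_j$ and then an element with law $q_j$. The tiny weights $a_j$ keep $\mu$ from being too small at any distance. The weights $b_j$ will be large but sparse, and they limit the time that the walk spends on a given scale.

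For $n\ge1$ we split $\mu$ into short and long steps:
\[
\nu_n:=\sum_{j<n}t_jq_j,\qquad\kappa_n:=\sum_{j\ge n}t_jq_j,\qquad T_n:=\sum_{j\ge n}t_j,\qquad l_n:=\frac{\kappa_n}{T_n} .
\]
Thus $l_n$ is the law of a long step. We record two of its properties.

\begin{LM}\label{lm:long}
For all $n\ge1$ and $y,z\in\Gamma$,
\begin{equation}\label{eq:lip}
e^{-|y|/r_n}\,l_n(z)\le l_n(y^{-1}z)\le e^{|y|/r_n}\,l_n(z).
\end{equation}
Moreover,
\begin{equation}\label{eq:floor}
l_n(z)\ge15\,e^{-2|z|/r_n}\qquad\text{if }|z|\ge3\Psi(2r_n).
\end{equation}
\end{LM}
\begin{proof}
We have $\big||y^{-1}z|-|z|\big|\le|y|$, and $r_j\ge r_n$ for $j\ge n$. So \eqref{eq:lip} holds for each such $q_j$, and therefore for their mixture.

Write $r=r_n$. Since $T_n\le1$, $t_n\ge a_n/2$ and $8^n=r^{3/2}$,
\[
l_n(z)\ge t_nq_n(z)\ge\frac{e^{-|z|/r}}{2r^{3/2}Z(2r)^2} .
\]
As $r\ge4$, we have $30r^{3/2}\le(2r)^3\le Z(2r)^3$. Hence $l_n(z)\ge15e^{-|z|/r}Z(2r)^{-5}$. If $|z|\ge3\Psi(2r)$, then $e^{|z|/r}\ge Z(2r)^6$, and \eqref{eq:floor} follows.
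\end{proof}

The short steps enter our estimates only through the number
\begin{equation}\label{eq:delta}
\delta_n:=\frac1{T_n}\sum_{x\in\Gamma}\nu_n(x)\big(e^{2|x|/r_n}-1\big).
\end{equation}

\begin{PROP}\label{prop:delta}
Assume that $r_n\ge2\Psi(2r_j)$ for every $j<n$ with $b_j>0$. Then
\[
\delta_n\le\frac4{r_n}\cdot\frac{1+\sum_{j<n}b_j\Psi(2r_j)}{\sum_{j\ge n}b_j} .
\]
\end{PROP}
\begin{proof}
For $j<n$ let $M_j:=\sum_xq_j(x)e^{2|x|/r_n}$ and $p:=4r_j/r_n\in(0,1]$. By Jensen's inequality,
\[
M_j\le\Big(\sum_xq_j(x)e^{|x|/(2r_j)}\Big)^p=\Big(\frac{Z(2r_j)}{Z(r_j)}\Big)^p\le Z(2r_j)^p=\exp\Big(\frac{2\Psi(2r_j)}{r_n}\Big).
\]
Since $u^p-1\le p(u-1)$ for $u\ge1$, we get $M_j-1\le pZ(2r_j)$. Thus
\[
\sum_{j<n}a_j(M_j-1)\le\frac4{r_n}\sum_{j\ge1}8^{-j}4^j=\frac4{r_n} .
\]
If $b_j>0$, the exponent $2\Psi(2r_j)/r_n$ is at most $1$. Then $M_j-1\le4\Psi(2r_j)/r_n$, because $e^u-1\le2u$ on $[0,1]$. It remains to insert these bounds in
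\[
\delta_n=\frac{\sum_{j<n}(a_j+b_j)(M_j-1)}{\sum_{j\ge n}(a_j+b_j)} .\qedhere
\]
\end{proof}

\section{Green function estimates}\label{sec:green}
\noindent
In this section the group and the walk are arbitrary, and $g(x):=G(x,e)$. By irreducibility $g>0$. We first show that $g$ has to decay, and then that a Harnack inequality limits the speed of the decay.

\begin{LM}\label{lm:l6}
If $\Gamma$ does not have polynomial growth, then $g\in\ell^6(\Gamma)$, and $g$ is harmonic in $\Gamma\setminus\{e\}$.
\end{LM}
\begin{proof}
Right translations are isometries of $\ell^2$. Hence, for real $f\in\ell^2$,
\[
\langle(I-P)f,f\rangle=\frac12\sum_{u\in\Gamma}\mu(u)\|f(\cdot\,u)-f\|_2^2 .
\]
This identity does not require $\mu$ to be symmetric. Each $s\in S$ is a product $u_1\cdots u_m$ of elements of the support of $\mu$, and $\|f(\cdot\,s)-f\|_2\le\sum_i\|f(\cdot\,u_i)-f\|_2$. Theorems \ref{tm:gromov} and \ref{tm:sobolev} therefore give
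\[
\|f\|_6^2\le c_1\langle(I-P)f,f\rangle .
\]
For $\lambda\in(0,1)$ the function $g_\lambda:=\sum_{m\ge0}\lambda^mP^m\mathbf 1_{\{e\}}$ belongs to $\ell^2$ and solves $(I-\lambda P)g_\lambda=\mathbf 1_{\{e\}}$. Thus
\[
\|g_\lambda\|_6\ge g_\lambda(e)=\langle(I-\lambda P)g_\lambda,g_\lambda\rangle\ge\lambda\langle(I-P)g_\lambda,g_\lambda\rangle\ge\frac{\lambda}{c_1}\|g_\lambda\|_6^2 .
\]
Letting $\lambda\uparrow1$ we obtain $\|g\|_6\le c_1$ by monotone convergence. Finally, $g=Pg+\mathbf 1_{\{e\}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:lower}]
Put $R_j:=\Phi_K(2^j)$ and $\Sigma_n:=\sum_{j\le n}2^{-j}R_j$. We may assume that $R_n<\infty$. Then $R_0\le\dots\le R_n$ are integers and $R_j\ge2^j$, so $\Sigma_n\ge n+1$. If $\Gamma$ has polynomial growth, the claim follows from Lemma \ref{lm:Z}(a). Otherwise Lemma \ref{lm:l6} applies.

Let $m(s):=\min_{B_s}g$. Fix $j\le n$ and an integer $s>R_j$. If $|x|=s$, then $g$ is harmonic in $B(x,R_j)$, so $g\ge g(x)/K$ on $B(x,2^j)$. These balls cover $B_{s+2^j}\setminus B_s$, as one sees by following a geodesic from $e$. Hence $m(s+2^j)\ge m(s)/K$. By iteration,
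\begin{equation}\label{eq:chain}
m(s+t)\ge K^{-1-t/2^j}m(s)\qquad\text{for integers }s>R_j,\ t\ge0 .
\end{equation}
For $j<n$ this gives
\[
m(R_{j+1}+1)\ge K^{-1-R_{j+1}/2^j}m(R_j+1)\ge K^{-3R_{j+1}/2^{j+1}}m(R_j+1).
\]
We multiply these inequalities and use \eqref{eq:chain} once more with $j=n$. For every $x\in\Gamma$ we get
\[
g(x)\ge m(R_n+1+|x|)\ge m(R_0+1)\,K^{-3\Sigma_n}K^{-|x|/2^n} .
\]
Taking sixth powers and summing over $x$ yields
\[
Z\Big(\frac{2^n}{6\log K}\Big)\le\Big(\frac{\|g\|_6}{m(R_0+1)}\Big)^6K^{18\Sigma_n} .
\]
The first factor on the right does not depend on $n$, and $\Sigma_n\ge1$. The theorem follows by taking logarithms.
\end{proof}

Lemma \ref{lm:l6} also restricts the Martin boundary.

\begin{PROP}\label{prop:martin}
If a transient random walk on $\Gamma$ has a one-point Martin boundary, then $\Gamma$ has subexponential growth.
\end{PROP}
\begin{proof}
We may assume that the growth is not polynomial, so that $g\in\ell^6$. Since $G(x,z)=g(z^{-1}x)$, the finite limit $\chi(x):=\lim_{|w|\to\infty}g(wx)/g(w)$ exists for each $x$. Clearly $\chi(e)=1$ and $\chi(xy)=\chi(x)\chi(y)$.

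Suppose that $\chi(x)>1$. Then $x$ has infinite order, so $g(x^{m+1})/g(x^m)\to\chi(x)$. This is impossible because $g$ is bounded. Applying this also to $x^{-1}$ shows that $\chi\equiv1$.

Fix $r>0$. For all $s\in S$ and all $w$ outside a finite set we now have $g(ws)\ge e^{-1/(6r)}g(w)$. Following geodesics, we get $g(x)\ge c_1e^{-|x|/(6r)}$ for all $x$, with $c_1$ depending on $r$. Thus $Z(r)\le c_1^{-6}\|g\|_6^6<\infty$, and Lemma \ref{lm:Z}(c) applies.
\end{proof}

\section{Estimates of the Green function of a finite set}\label{sec:finite}
\noindent
We return to the walk \eqref{eq:mu}. Fix $n$ with $\delta_n\le1/2$, and drop the index $n$ from $r_n$, $\nu_n$, $\kappa_n$, $T_n$, $l_n$ and $\delta_n$.

Let $A\subset\Gamma$ be finite and non-empty. The matrix $Q_A(x,y):=\nu(x^{-1}y)$, $x,y\in A$, has row sums at most $1-T<1$. We can therefore define
\[
U_A:=(I-Q_A)^{-1}=\sum_{m\ge0}Q_A^m,\qquad\eta_A(x):=T\sum_{y\in A}U_A(x,y)>0 .
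\]
The matrix $U_A$ is the Green function of the walk stopped when it leaves $A$ or makes a long step, and $\eta_A/T$ is the mean of this stopping time. The probability that the walk is stopped by a short step landing at $z\notin A$ equals
\[
E_A(x,z):=\sum_{y\in A}U_A(x,y)\,\nu(y^{-1}z).
\]
The next proposition bounds $U_A$ and $E_A$ by multiples of $\eta_A$, whatever the shape of $A$.

\begin{PROP}\label{prop:dynkin}
For all $x\in A$ and $z\notin A$,
\begin{align}
T\sum_{y\in A}U_A(x,y)\,e^{2d(x,y)/r}&\le\frac{\eta_A(x)}{1-\delta},\label{eq:moment}\\
E_A(x,z)&\le\frac{\delta\,\eta_A(x)}{e^{2d(x,z)/r}-1}.\label{eq:exit}
\end{align}
\end{PROP}
\begin{proof}
Fix $x\in A$ and put $\varphi(y):=e^{2d(x,y)/r}-1$. Then $\varphi\ge0$ and $\varphi(x)=0$. The measure $\nu$ has mass $1-T$, and \eqref{eq:delta} says that $\sum_u\nu(u)e^{2|u|/r}=1-T+\delta T$. By the triangle inequality, for every $y$,
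\begin{align*}
\sum_{z\in\Gamma}\nu(y^{-1}z)\varphi(z)&\le(1+\varphi(y))(1-T+\delta T)-(1-T)\\
&=\varphi(y)-(1-\delta)T\varphi(y)+\delta T .
\end{align*}
Splitting the sum according to whether $z\in A$, we obtain for $y\in A$
\[
(1-\delta)T\varphi(y)+\sum_{z\notin A}\nu(y^{-1}z)\varphi(z)\le(I-Q_A)\varphi(y)+\delta T .
\]
Multiply by $U_A(x,y)\ge0$ and sum over $y\in A$. Since $U_A(I-Q_A)\varphi(x)=\varphi(x)=0$,
\[
(1-\delta)T\sum_{y\in A}U_A(x,y)\varphi(y)+\sum_{z\notin A}E_A(x,z)\varphi(z)\le\delta\,\eta_A(x).
\]
All terms on the left are non-negative. The first sum gives \eqref{eq:moment}, and a single term of the second gives \eqref{eq:exit}.
\end{proof}

\begin{COR}\label{cor:moment}
For $x\in A$ put $\Lambda(x):=e^{|x|/r}(1-\delta)^{-1/2}$. Then
\[
T\sum_{y\in A}U_A(x,y)e^{|y|/r}\le\Lambda(x)\eta_A(x),\qquad T\sum_{y\in A}U_A(x,y)e^{-|y|/r}\ge\frac{\eta_A(x)}{\Lambda(x)} .
\]
\end{COR}
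\begin{proof}
The numbers $TU_A(x,y)/\eta_A(x)$, $y\in A$, form a probability distribution. The first bound follows from $|y|\le|x|+d(x,y)$, the Cauchy--Schwarz inequality and \eqref{eq:moment}. The second follows from the first by the convexity of $u\mapsto1/u$.
\end{proof}

\section{Proof of the Harnack inequality}\label{sec:harnack}
\noindent
We keep the setting of Section \ref{sec:finite}. Define the Poisson kernel of the stopped walk by
\[
H_A(x,z):=\sum_{y\in A}U_A(x,y)\kappa(y^{-1}z)+E_A(x,z)\mathbf 1_{\{z\notin A\}},\qquad x\in A,\ z\in\Gamma .
\]
A long step may land inside $A$, so here $z$ ranges over the whole group.

\begin{LM}\label{lm:poisson}
If $f\ge0$ is harmonic in $A$, then $f(x)=\sum_{z\in\Gamma}H_A(x,z)f(z)$ for all $x\in A$.
\end{LM}
\begin{proof}
Since $\mu=\nu+\kappa$, the equation $Pf=f$ at $y\in A$ reads
\[
(I-Q_A)f(y)=\sum_{z\in\Gamma}\kappa(y^{-1}z)f(z)+\sum_{z\notin A}\nu(y^{-1}z)f(z),
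\]
and both sums are finite. Now apply the finite matrix $U_A$.
\end{proof}

The kernel $H_A$ is comparable to the product of a function of $x$ and a function of $z$.

\begin{LM}\label{lm:product}
Let $R:=3\Psi(2r)$ and $x\in A\cap B_r$. If $z\in A$ or $|z|>R$, then
\[
\Lambda(x)^{-1}\eta_A(x)\,l(z)\le H_A(x,z)\le(\Lambda(x)+\delta)\,\eta_A(x)\,l(z).
\]
\end{LM}
\begin{proof}
Recall that $\kappa=Tl$. By \eqref{eq:lip} and Corollary \ref{cor:moment}, the first term of $H_A(x,z)$ lies between $\Lambda(x)^{-1}\eta_A(x)l(z)$ and $\Lambda(x)\eta_A(x)l(z)$.

The second term vanishes for $z\in A$. If $z\notin A$ and $|z|>R\ge2r$, then $d(x,z)\ge|z|-r\ge r$. Hence
\[
e^{2d(x,z)/r}-1\ge\tfrac12e^{2d(x,z)/r}\ge\tfrac1{2e^2}e^{2|z|/r}\ge\tfrac1{15}e^{2|z|/r} .
\]
Now \eqref{eq:exit} and \eqref{eq:floor} give $0\le E_A(x,z)\le\delta\eta_A(x)l(z)$.
\end{proof}

From now on we write the index $n$ again.

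\begin{PROP}\label{prop:BHI}
Assume that $\delta_n\le1/2$, and let $R\ge3\Psi(2r_n)$ and $D\subset\Gamma$. Let $f,h\ge0$ be harmonic in $D\cap B_R$ and vanish on $B_R\setminus D$. If $s\le r_n$ and $x,y\in B_s$, then
\begin{equation}\label{eq:cross}
f(x)h(y)\le L^2(L+\delta_n)^2f(y)h(x),\qquad L:=\frac{e^{s/r_n}}{\sqrt{1-\delta_n}} .
\end{equation}
The constant in \eqref{eq:cross} is at most $400$, and $\Phi_{400}(r_n)\le3\Psi(2r_n)$.
\end{PROP}
\begin{proof}
The assumptions on $f$ and $h$ persist when $R$ is decreased, so let $R=3\Psi(2r_n)$. If $x$ or $y$ lies outside $D$, both sides of \eqref{eq:cross} are zero. Otherwise take $A=D\cap B_R$. The function $f$ vanishes at the points $z$ not covered by Lemma \ref{lm:product}. So Lemmas \ref{lm:poisson} and \ref{lm:product} give, for $w\in\{x,y\}$,
\[
L^{-1}\eta_A(w)\sum_zl_n(z)f(z)\le f(w)\le(L+\delta_n)\,\eta_A(w)\sum_zl_n(z)f(z).
\]
In particular the sum is finite. The same holds for $h$, and \eqref{eq:cross} follows by multiplying these bounds.

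Since $L\le e\sqrt2<4$, the constant is at most $4^2\cdot5^2=400$. The choice $D=\Gamma$, $h\equiv1$ and $s=r_n$ gives the last assertion.
\end{proof}

It remains to choose the weights $b_j$.

\begin{proof}[Proof of Theorem \ref{tm:upper}]
Write $\rho_k=r_{n_k}$ and $\Psi_k:=\Psi(2\rho_k)$. Put $b_{n_k}:=2^{-k}$, and $b_j:=0$ for all other $j$. We take the walk \eqref{eq:mu} with these weights.

\emph{The bound on $\delta_n$.} Suppose that $24\Psi_k\le r_n\le\rho_{k+1}$. Then $n_k<n\le n_{k+1}$, so $\sum_{j\ge n}b_j=2^{-k}$ and Proposition \ref{prop:delta} applies. As $\Psi(r)/r$ is non-decreasing, $\Psi_i\le4^{i-k}\Psi_k$ for $i\le k$. Also $\Psi_k\ge2^k$. Therefore
\[
1+\sum_{i\le k}2^{-i}\Psi_i\le2^{-k}\Psi_k+2^{1-k}\Psi_k=3\cdot2^{-k}\Psi_k,
\]
and we obtain
\begin{equation}\label{eq:good}
\delta_n\le\frac{12\Psi_k}{r_n}\le\frac12\qquad\text{whenever }24\Psi_k\le r_n\le\rho_{k+1} .
\end{equation}

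\emph{Transience.} Let $N_k$ be the time of the first step whose label is at least $n_k$. Since $T_{n_k}\ge2^{-k}$, we have $\bbE N_k\le2^k$. Given all the labels, the law of $X_m$ for $m\ge N_k$ is a convolution of probability measures, one of which is some $q_j$ with $j\ge n_k$. Its atoms are thus at most $1/Z(\rho_k)\le4^{-k}$. As $N_k\uparrow\infty$ almost surely,
\[
G(e,e)\le\bbE N_1+\sum_{k\ge1}4^{-k}\,\bbE N_{k+1}<\infty .
\]

\emph{Proof of (i).} Let $r_n$ be the smallest power of $4$ that is at least $r$. Then $r_n<4r$ and $24\Psi_k\le r_n\le\rho_{k+1}$. By \eqref{eq:good}, Proposition \ref{prop:BHI} applies with $s=r$ and $R=3\Psi(8r)$. This proves \eqref{eq:BHI}. Taking $D=\Gamma$ and $h\equiv1$ gives the bound on $\Phi_{400}(r)$.

\emph{Proof of (ii).} Choose $k$ with $\rho_k<r\le\rho_{k+1}$, and put $r':=\max\{r,24\Psi_k\}$. Then (i) applies to $r'$, and $r'\le24\Psi(2r)$. Hence
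\[
\Phi_{400}(r)\le\Phi_{400}(r')\le3\Psi(8r')\le3\Psi\big(192\Psi(2r)\big).
\]

\emph{Proof of (iii).} For $z\in D$, the function $G_D(\cdot,z)$ is finite, harmonic in $D\setminus\{z\}$ and zero outside $D$. It is positive on $D$, because $\mu>0$.

Fix $x,y\in D$, let $s=\max\{|x|,|y|\}$, and take $n=n_{k+1}$ with $k$ large. By \eqref{eq:good} and the assumption on $\rho_{k+1}$ we have $\delta_n\le1/(2k)$. So the constant in \eqref{eq:cross}, which we call $\gamma_k$, tends to $1$ as $k\to\infty$. For all $z,z'\in D$ with $|z|,|z'|>3\Psi_{k+1}$, Proposition \ref{prop:BHI} gives
\[
\frac{G_D(x,z)}{G_D(y,z)}\le\gamma_k\,\frac{G_D(x,z')}{G_D(y,z')} .
\]
The logarithm of the ratio therefore satisfies the Cauchy criterion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tm:main}]
(a) If $\Phi_K(r)\le cr$, then Theorem \ref{tm:lower} and the monotonicity of $Z$ give $\log Z(r)=O(\log r)$. By Lemma \ref{lm:Z}(a) and Theorem \ref{tm:gromov}, $\Gamma$ is virtually nilpotent. The converse follows from Theorems \ref{tm:gromov} and \ref{tm:HS}.

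(b) Let $\Phi_K(r)\le cr^\theta$, where we may take $\theta>1$. Theorem \ref{tm:lower} gives $\log Z(r)=O(r^{\theta-1})$, so Lemma \ref{lm:Z}(b) yields
\begin{equation}\label{eq:growth}
\log V(r)=O(r^{1-1/\theta}).
\end{equation}
Conversely, if $\log V(r)=O(r^\alpha)$, then $\Psi(r)=O(r^{1/(1-\alpha)})$. The walk of Theorem \ref{tm:upper} then satisfies
\begin{equation}\label{eq:allscales}
\Phi_{400}(r)\le c_1r^{1/(1-\alpha)^2},\qquad r\ge1 .
\end{equation}

To obtain a finite moment of order $\beta<1-\alpha$, we use smaller weights. Fix $\sigma\in[1/2,1)$ with $\beta<\sigma(1-\alpha)$. Let $\rho_1=4$, and let $\rho_{k+1}$ be the smallest power of $4$ with $\rho_{k+1}^{1-\sigma}\ge16\Psi(2\rho_k)$. Then $\rho_k<\rho_{k+1}\le c_2\rho_k^{c_3}$. Write $\rho_k=r_{n_k}$, put $b_{n_k}:=\rho_k^{-\sigma}\le2^{-k}$, and let the other $b_j$ be zero. Proposition \ref{prop:delta} gives
\[
\delta_{n_{k+1}}\le4\big(1+\Psi(2\rho_k)\big)\rho_{k+1}^{\sigma-1}\le\frac12 .
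\]
By Proposition \ref{prop:BHI}, for $\rho_k<r\le\rho_{k+1}$ we get $\Phi_{400}(r)\le3\Psi(2\rho_{k+1})\le c_4r^{c_5}$.

By Jensen's inequality, $\sum_xq_j(x)|x|\le2r_j\log(Z(2r_j)/Z(r_j))\le\Psi(2r_j)$. Moreover $a_j\Psi(2r_j)\le2^{1-j}$. Since $\beta<1$ and $\Psi(2r_j)\ge1$,
\[
\sum_x\mu(x)|x|^\beta\le\sum_jt_j\Psi(2r_j)^\beta\le c_6\sum_j2^{-j}+c_6\sum_k\rho_k^{\beta/(1-\alpha)-\sigma}<\infty .
\]

(c) If $\Phi_K$ is finite everywhere, then so is $Z$, by Theorem \ref{tm:lower}. Lemma \ref{lm:Z}(c) shows that the growth is subexponential. The converse is Theorem \ref{tm:upper}(ii).

(d) Combine Proposition \ref{prop:martin} with Theorem \ref{tm:upper}(iii) for $D=\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exponent}]
Let $\theta_0:=1/(1-\alpha)$, so that $\alpha\theta_0=\theta_0-1$. Lemma \ref{lm:Z}(b) gives $\log Z(r)\le r^{\theta_0-1+o(1)}$. For small $\varepsilon>0$, \eqref{eq:Z} with $R=r^{\theta_0-\varepsilon}$ gives
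\[
\log Z(r)\ge r^{\theta_0-1-\alpha\varepsilon-o(1)}-r^{\theta_0-1-\varepsilon} .
\]
Since $\alpha<1$, it follows that $\log Z(r)=r^{\theta_0-1+o(1)}$ and $\Psi(r)=r^{\theta_0+o(1)}$. The first assertion is now Theorem \ref{tm:upper}(i), with a sequence satisfying $\rho_{k+1}\ge(24\Psi(2\rho_k))^k$.

Suppose that a walk attains the exponent $\theta$. Then $\theta\ge1$, because $\Phi_K(s)\ge s$. Fix $N$, take a large $r$ as in the definition, and choose $n$ with $2^n\le r^N<2^{n+1}$. For $2^j<r$ we have $\Phi_K(2^j)\le\Phi_K(r)\le r^\theta$. Hence
\[
\sum_{j=0}^n\frac{\Phi_K(2^j)}{2^j}\le2r^\theta+(n+1)2^{n(\theta-1)}\le2\cdot2^{(n+1)\theta/N}+(n+1)2^{n(\theta-1)} .
\]
By Theorem \ref{tm:lower} the left side is at least $2^{n(\theta_0-1-o(1))}$. Letting $r\to\infty$ we get $\theta_0-1\le\max\{\theta/N,\theta-1\}$. As $N$ is arbitrary, $\theta\ge\theta_0$.
\end{proof}

\begin{REM}
A weak form of Grigorchuk's gap conjecture \cite{Gri14} asserts that, for some $\alpha>0$, the bound $\log V(r)=O(r^\alpha)$ forces $\Gamma$ to be virtually nilpotent. By \eqref{eq:growth} and \eqref{eq:allscales}, this is equivalent to the following statement: for some $\theta>1$, every group carrying a random walk with $\Phi_K(r)=O(r^\theta)$ for some $K$ is virtually nilpotent.
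\end{REM}

\end{document}
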